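# Convergence of discrete Ricci flow and discrete uniformization without mesh regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the area-normalized unified discrete surface Ricci flow, with Delaunay surgery, converges to Hamilton's Ricci flow under mesh refinement. We also prove that discrete uniformization converges to smooth uniformization in every genus. Nothing is assumed about the angles of the triangles. The only condition on the mesh is $h^2\log(1/\ell)\to0$, where $h$ is the mesh size and $\ell$ the least distance between vertices, and this condition is sharp for uniformization. The same method proves the conjecture of Luo, Luo, Rao and Zhao that discrete Riemann mappings converge for arbitrary nets.

## 1. Introduction

Zhang, Guo, Zeng, Luo, Yau and Gu [Z] unified circle packings, the discrete Yamabe flow, virtual radius packings and their mixtures as discretizations of the surface Ricci flow. We ask whether these discretizations compute the smooth objects that they imitate.

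### Known results

On a fixed mesh, existence and uniqueness are known for the main schemes [CL, GLSW, GGLSW, Ri, BL]. Convergence under refinement is known in the following cases.

* Planar circle packings converge to the Riemann map, by Rodin–Sullivan and He–Schramm [RS, HS]. See [CLX] for tori.
* For the Yamabe scheme on closed surfaces, the best results, following [GLW], are those of Wu–Zhu [WZ] and Luo–Wu–Zhu [LWZ]. They give an $O(h)$ error, but require angles bounded below and a uniformly strict Delaunay condition, so that no surgery occurs.
* Lin–Liu [LL] proved convergence with surgery for equilateral meshes of Jordan domains, as conjectured in [LSW]. For general nets, convergence of discrete Riemann mappings is Conjecture 1.7 of [LLRZ].
* For the unified schemes, Glickenstein–Sidbury [GS] prove subsequential convergence of maps, assuming nondegenerate triangles and a local rigidity condition.

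We know of no earlier theorem, even on regular meshes, that the discrete flow itself converges to Hamilton's flow.

### New results

Let $(S,g)$ be a closed connected oriented Riemannian surface, with distance $d$, curvature $K_g$ and Laplacian $\Delta$. Let $T_n$ be triangulations by convex geodesic triangles with angles in $(0,\pi)$, and let $V_n$ be their vertex sets. Let $h=h_n$ be the largest diameter of a face and $\ell=\ell_n$ the least distance between vertices. Assume
$$h\to0,\qquad h^2\log(1/\ell)\to0.\tag{$*$}$$
For example, $\ell\ge e^{-1/h}$ suffices for the second condition.

Replace each face by the Euclidean triangle with the same side lengths $l_{ij}$. Let $m_i$ be one third of the area of these triangles at the vertex $v_i$. Give each vertex a real weight $w_i$, which is $\varepsilon_i\gamma_i^2$ in [Z], and put $r_i=\sqrt{|w_i|}$. The unified conformal change by $u\in\mathbb R^{V_n}$ is
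$$w_i(u)=e^{2u_i}w_i,\qquad l_{ij}(u)^2=w_i(u)+w_j(u)+e^{u_i+u_j}(l_{ij}^2-w_i-w_j).\tag{1.1}$$
We allow two kinds of weights.

**(S)** The signs are arbitrary, and $r_i$ is at most one third of the distance from $v_i$ to the nearest other vertex. This covers the Yamabe ($w=0$), inversive distance, virtual radius and mixed schemes. The triangulation is made weighted Delaunay and kept so by surgery.

**(T)** All weights are positive, $0\le l_{ij}^2-w_i-w_j\le2r_ir_j$ on the edges of $T_n$, and adjacent radii have uniformly bounded ratios. This covers tangential and Thurston packings.

Write $P(u)$ for the resulting surface, constructed in §3, and $K_i(u)$ for its angle defects. The notation $u_n\to\varphi$ means $\max_i|u_{n,i}-\varphi(v_i)|\to0$.

Put $\bar K=2\pi\chi(S)/\mathrm{Area}(g)$. The normalized Ricci flow $e^{2\varphi(t)}g$ is given by
$$\partial_t\varphi=\bar K-e^{-2\varphi}(K_g-\Delta\varphi),\qquad\varphi(0)=0.$$
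It exists for all time [Ha]. In the discrete flow we divide the angle defect by an area element, as Ge–Xu [GX] do.

**Theorem A.** *For every $T<\infty$ and all large $n$, the solution $u_n$ of*
$$\dot u_i=\bar K-\frac{K_i(u)}{m_ie^{2u_i}},\qquad u(0)=0,$$
*exists on $[0,T]$, and $u_n(t)\to\varphi(t)$ uniformly in $t$. If $\chi(S)\le0$, this holds on $[0,\infty)$.*

The surface $P(u)=P^0(u)$ has hyperbolic and spherical companions $P^{-1}(u)$ and $P^{1}(u)$ with the same scheme coefficients (§6).

**Theorem B.** *Let $\varphi$ be a smooth function on $S$.*

1. *Suppose $\kappa_n\in\mathbb R^{V_n}$ has sum $2\pi\chi(S)$, satisfies $|\kappa_{n,i}|\le Cm_i$, and converges weakly to the curvature measure of $e^{2\varphi}g$. Then for large $n$ there are $u_n$ with $K(u_n)=\kappa_n$ and $u_n\to\varphi$.*
2. *If $e^{2\varphi}g$ has constant curvature $k\in\{-1,0,1\}$, then for large $n$ there are $u_n\to\varphi$ such that $P^k(u_n)$ has no cone singularities.*

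In both theorems the distance functions also converge uniformly. For the Yamabe scheme, the surfaces in B(2) are the canonical discrete uniformizations, by the uniqueness theorems of [GLSW, GGLSW, Ri]. In §9 we show that Theorem B fails if $h^2\log(1/\ell)$ is only assumed to be small. We obtain no rate of convergence.

The last theorem needs no separation condition. The *dome* of a closed set $X\subset\hat{\mathbb C}$ is the boundary of its convex hull in $\mathbb H^3$. Let $\Omega\subsetneq\mathbb C$ be a simply connected domain, and let $V\subset\Omega$ and $W\subset\mathbb D$ be relatively closed discrete sets. A *discrete Riemann mapping* is a bijection $V\to W$ induced by an orientation-preserving isometry between the domes of $V\cup(\hat{\mathbb C}\setminus\Omega)$ and $W\cup(\hat{\mathbb C}\setminus\mathbb D)$. One exists if $V$ meets both sides of every crosscut of $\Omega$ [LLRZ, Theorem 1.6].

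**Theorem C** (Conjecture 1.7 of [LLRZ]). *Let $V_n\ni z_0$ be $1/n$-nets in $\Omega$, and let $f_n:V_n\to W_n$ be discrete Riemann mappings with $f_n(z_0)=0$. After rotations of $\mathbb D$, the maps $f_n$ converge to the normalized Riemann map, uniformly on compact sets.*

### Method

The key is Lemma 2.2. Under a discrete conformal change, the logarithmic derivative of the distance between two vertices is an average of $\dot u$ against a *positive* measure, whatever the shapes of the triangles. Equicontinuity of $u$ can therefore replace gradient estimates.

We prove equicontinuity by level-set and length–area arguments in the style of Stampacchia and Courant–Lebesgue; compare [GJN] for the linear planar problem. Section 3 adapts the Epstein–Penner construction [EP], as used in [GLSW, BL, Lu]. Section 7 uses Evans's perturbed test functions [Ev].

Constants $c,C>0$ are independent of $n$, and $n$ is always large. Balls $B(x,r)$ refer to $d$. Functions on $V=V_n$ are multiplied pointwise and are also regarded as atomic measures.

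## 2. The variation of length

A *weighted surface* $P$ is a triangulation of $S$ by Euclidean triangles, with loops and multiple edges allowed, together with vertex weights. Let $g_P$ be its metric.

There is a unique continuous function $q$ with $q(v_i)=-w_i$ that has the form $\mathrm{const}-|x-c_\tau|^2$ on each face $\tau$. The point $c_\tau$ is the power center. For an edge $e=ij$ between faces $\tau,\tau'$, let $p_{e,\tau}$ be the signed distance from the line of $e$ to $c_\tau$, positive on the side of $\tau$. Put
$$d_{ij}=\frac{l_e^2+w_i-w_j}{2l_e},\qquad l_e^*=p_{e,\tau}+p_{e,\tau'}.$$
Then $\sum_e l_el_e^*=2\,\mathrm{Area}(P)$. Call $P$ *Delaunay* if all $l_e^*\ge0$ and all $d_{ij}>0$. We assume this throughout the section.

A *segment* is a geodesic with no vertex in its interior. The inward normal derivative of $q$ along $e$ is $2p_{e,\tau}$, and its derivative along $e$ at $v_i$ is $2d_{ij}$. Hence, along any unit-speed segment,
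$$q''\ge-2\ \text{ as a distribution},\qquad q'>0\ \text{ on leaving a vertex}.\tag{2.1}$$

Define the *size* $H$ by $H^2=\max|q|$. Follow a segment from $x\in\tau$ for a distance $|\nabla q(x)|/2$, in a generic direction near $\nabla q(x)$. By (2.1), this gives $|\nabla q(x)|^2/4\le2H^2$. Thus
$$|x-c_\tau|=|\nabla q(x)|/2\le\sqrt2\,H.\tag{2.2}$$

**Lemma 2.1.** *(a) Gluing the faces along the edges with $l_e^*=0$ produces convex polygons with all angles less than $\pi$. We call them blocks.*

*(b) $P$ is tiled by triangles, one for each oriented edge $e=ij$, with apex $v_i$, height $d_{ij}$ and base $e^*$ of length $l_e^*$. The two orientations of $e$ share their base.*

The triangles with apex $v_i$ form the *cell* of $v_i$. Its area is $A_i=\frac12\sum_{e=ij}d_{ij}l_e^*$ and its diameter is $O(H)$.

*Proof.* (a) Within a block, the derivative of $q$ at a vertex in direction $\theta$ is positive and has the form $a\cos(\theta-\theta_0)$. So no vertex is interior, and each corner is less than $\pi$. A shortest noncontractible loop in the block would be a closed geodesic on which $q''=-2$, which is impossible. The block is therefore a flat disc with convex boundary.

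(b) Unfold $\tau$ and $\tau'$, and let $e^*=[c_\tau,c_{\tau'}]$. For $c\in e^*$ and $x\in e$, the vector $2(c-x)$ is a subgradient of $q$ at $x$. This also makes sense at $x=v_i$, where the vector makes an acute angle with $e$.

Along the geodesic from $x$ in this direction, (2.1) gives $q'\ge0$ up to length $|c-x|$. So the geodesic does not arrive at a vertex, and its endpoint is independent of $x$. Each of the stated triangles thus maps into $P$ by an orientation-preserving local isometry. These maps agree along common sides and form a 2-cycle. Its total area is $\frac12\sum l_el_e^*=\mathrm{Area}(P)$, so it has degree one and is a tiling. ∎

Define
$$(Lf)_i=\sum_{e=ij}\frac{l_e^*}{l_e}(f_i-f_j),\qquad E(f)=\sum_if_i(Lf)_i=\sum_e\frac{l_e^*}{l_e}(f_i-f_j)^2.$$

For each face, take $\mathbb R^3$ with a basis $X_i,X_j,X_k$ and the bilinear form
$$\langle X_i,X_i\rangle=-w_i,\qquad\langle X_i,X_j\rangle=\tfrac12(l_{ij}^2-w_i-w_j).$$
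Identify the face with the triangle $X_iX_jX_k$. Then $q=\langle X,X\rangle$ and $g_P=-\langle dX,dX\rangle$. The change (1.1) replaces $X_i$ by $e^{u_i}X_i$. We identify the new triangle with the old one by radial projection, so that all metrics live on $S$.

**Lemma 2.2.** *Let $u$ move with velocity $f$, and extend $f$ affinely to the current faces. Then*
$$\dot q=2fq,\qquad\dot g_P=2fg_P-dq\,df,\qquad\dot K=Lf,\qquad\tfrac{d}{ds}\mathrm{Area}=\sum_el_el_e^*\,\tfrac{f_i+f_j}2.$$
*For a segment $\gamma$ of length $a$,*
$$\tfrac{d}{ds}\,\mathrm{length}(\gamma)=\int f\,d\mu,\qquad\mu=\Big(1+\frac{q''}2\Big)+\frac{q'(0)}2\,\delta_0-\frac{q'(a)}2\,\delta_a.\tag{2.3}$$
*The measure $\mu$ has total mass $a$. It is nonnegative, except for atoms of size $O(H)$ at endpoints that are not vertices.*

*Proof.* A point on a fixed ray moves by $\dot X=f(X)X$. This gives the first two formulas. The third is the known identity $\partial\theta_i/\partial u_j=p_{e,\tau}/l_e$ [Gl; Z, §4.1], together with scale invariance. The area formula follows by integrating $2f-\frac12\nabla q\cdot\nabla f$ by parts on each face.

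The derivative of the length is $\int_0^a(f-\frac12q'f')$. Integration by parts gives (2.3). The last assertions follow from (2.1) and (2.2). ∎

## 3. The discrete conformal class

Let $\nu_i$ be the least length of a path from $v_i$ to $V$ that is not a contractible loop in $(S\setminus V)\cup\{v_i\}$. Every edge at $v_i$ has length at least $\nu_i$. Call $P$ *separated* if $2r_i<\nu_i$ for all $i$. In that case $d_{ij}\ge l_e/4$, and $q_e:=\max_eq=d_{ij}^2-w_i>0$.

Call a sequence of functions $\kappa$ on $V_n$ *diffuse* if
$$\sum_{v_i\in B(x,r)}|\kappa_i|\le Cr^2\qquad\text{for all }x\text{ and all }r\ge h.$$

**Lemma 3.1.** *The initial surface has a Delaunay triangulation of size $O(h)$. It can be identified with $S$ so that its distance $d_0$ satisfies $|d_0-d|\le Ch$. Both $m$ and $K(0)$ are diffuse, and $\nu_i\ge\ell/2$. In case (S), $r_i\le0.4\,\nu_i$.*

*Proof.* Compare a face of $T_n$ with the triangles that have the same sides and curvature $\pm\max|K_g|$. By the angle comparison theorems and L'Huilier's area formula, each angle $\theta$ differs from its Euclidean counterpart $\theta^E$ by at most $C$ times the Euclidean area. Hence $|K_i(0)|\le Cm_i$ and $\theta=(1+O(h^2))\theta^E$.

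The vertex opposite the shortest side is at distance at least half the longest side from that side. The sector of this radius shows that the Euclidean area is at most $C$ times the Riemannian area. So $m$ and $K(0)$ are diffuse.

Identify edges by arclength and extend homeomorphically over the faces. Normal coordinates at a corner show that distances between boundary points of a face change by a factor $1+O(h^2)$. Replacing paths chord by chord gives the claims on $d_0$ and $\nu_i$.

In case (T), Thurston's lemma says that all choices of radii give nondegenerate triangles with $p_{e,\tau}\ge0$ [CL, §2]. Moreover
$$d_{ij}/l_e\ge r_i^2/(r_i+r_j)^2.\tag{3.1}$$
So $T_n$ is Delaunay for every $u$, and initially $H=O(h)$.

In case (S), begin with the unweighted Delaunay triangulation [BS]. Its circumradii are at most $h$. Increase the weights as $sw$, for $0\le s\le1$. The existence of a Delaunay triangulation is an open condition in $s$: subdivide each block by the lower convex hull of the points $(v_i,|v_i|^2-sw_i)$. Since $|\partial_sq|\le\max|w_i|$, the size stays $O(h)$. The condition is also closed, because only finitely many segments of bounded length join vertices. ∎

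We now define surgery in case (S). As $q_e>0$, the form on each face space has signature $(+,-,-)$, and its restriction to each edge plane has signature $(+,-)$. Glue the positive cones of the faces along the edge planes. Away from the vertex rays, the result $\mathcal C$ is a flat Lorentzian manifold with linear charts.

Let $\Phi$ be the function on $\mathcal C$ that is linear on each face cone and equals $1$ on $P$. Let $Z\in e$ be the maximum point of $q|_e$, and let $N$ be the unit normal to the edge plane pointing into $\tau$. With $p=p_{e,\tau}$, the inward unit normal to $e$ in $\tau$ is $(p/q_e)Z+\sqrt{1+p^2/q_e}\,N$. Therefore
$$\Phi(N)=-p\big/\sqrt{q_e(q_e+p^2)}.$$
This is odd and decreasing in $p$. So $\Phi$ is concave across $e$ exactly when $l_e^*\ge0$, and linear exactly when $l_e^*=0$.

We say that $P(u)$ *exists* if $\mathcal C$ can be cut into simplicial cones, spanned by vertex rays, so that the triangles with vertices $e^{u_i}X_i$ form a separated Delaunay surface.

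**Uniqueness.** Let $\Phi,\tilde\Phi$ come from two such decompositions. They agree on the vertex rays. On each cone of the first, $\Phi$ is linear and $\tilde\Phi$ is concave, so $\tilde\Phi\ge\Phi$. By symmetry they are equal.

**Openness.** For nearby $u$, take on each block the least concave homogeneous function with the new vertex values. The strict inequalities between blocks persist. So $P(u)$ exists nearby and uses only finitely many triangulations.

By analyticity, the triangulation changes locally finitely often along a line in $u$. Each change retriangulates blocks, which is the usual surgery by flips. The operator $L$ does not depend on how blocks are triangulated, so $K$ is $C^1$ with derivative $L=L_u$.

Let $\mathcal U_M$ be the convex open set of $u$ such that
$$\|u\|_\infty<M,\qquad|u_i-u_j|<\tfrac1{10}\ \text{ whenever }d(v_i,v_j)\le\sqrt h.$$
If $w=0$, omit the second condition. Write $d_u$ for the distance in $P(u)$.

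**Proposition 3.2.** *$P(u)$ exists for all $u\in\mathcal U_M$. With constants depending on $M$:*

*(a) $H\le Ch$, $\mathrm{Area}\le C$, $l_e\ge c\ell$ and $d_{ij}\ge cl_e$.*

*(b) $cd-Ch\le d_u\le Cd+Ch$.*

*(c) If $\rho\ge Ch$ and $a\le u\le b$ on $V\cap B(x,\rho)$, then $e^ad_0\le d_u\le e^bd_0$ on $V\cap B(x,c\rho)$.*

*Proof.* Consider $P(su)$ for as long as it exists. Lemma 2.2 bounds $H$ and the area.

A distance is locally Lipschitz in $s$. Wherever it is differentiable, its derivative equals that of the length of a minimizing path, which is a chain of segments. So (2.3) gives $|\partial_sd_{su}|\le M(d_{su}+Ch)$, and (b) follows.

For a path between vertices, (2.3) says that the logarithmic derivative of length is an average of the values of $u$ on the faces that the path meets. In (c) these faces lie in $B(x,\rho)$, by (b). This proves (c).

The same argument gives $\partial_s\log\nu_i\ge-M$, so $l_e\ge c\ell$. If $w\neq0$, it also gives $\partial_s\log\nu_i\ge u_i-\frac1{10}$, because the minimizing path has length $O(h)$. In case (S) we therefore keep $r_i\le0.45\,\nu_i$. This and (3.1) complete (a).

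It remains to show, in case (S), that existence for $s<s_0$ implies existence at $s_0$. Fix $n$. The edge lengths are bounded above and below. The bounds on $d_{ij}$ and (2.2) keep the angles away from $\pi$. So the triangles are uniformly nondegenerate, $|\dot g_P|$ is bounded, and the metrics are uniformly bi-Lipschitz.

The edges thus have bounded initial length and, apart from their ends, avoid a fixed neighborhood of $V$. They fall into finitely many isotopy classes. The number $\langle X_i,X_j\rangle$ attached to an edge depends only on its isotopy class, since the holonomy around a vertex ray fixes that ray pointwise. Hence one decomposition is Delaunay along a sequence $s\to s_0$. By the uniform bounds it defines $P(s_0u)$. ∎

This proof did not use the condition on $\ell$ in $(*)$.

## 4. An elliptic estimate

**Proposition 4.1.** *Suppose $u\in\mathcal U_M$ and $\|f\|_\infty\le C$, and suppose $K(u)$ and $L_uf$ are diffuse. If $d(v_i,v_j)\le r$ and $h\le r\le\frac12$, then*
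$$|f_i-f_j|\le C\big(|\log r|^{-1/2}+h^2\log(1/\ell)\big).$$

*Proof.* We identify a vertex set with the union of its cells. Connectedness refers to edges with $l_e^*>0$.

*Step 1: geometry.* A shortest path can be continued through a vertex $v_i$ only within a sector of angle $\max(-K_i,0)$. So a ball of radius $r$ in $P(u)$ has area at most $(\pi+\sum|K_i|)r^2$, where the sum is over the vertices in the ball. By Proposition 3.2(b),
$$A(V\cap B(x,r))\le Cr^2\qquad(r\ge h).\tag{4.1}$$
This uses only a bound on the total absolute curvature.

Since $d_{ij}\ge cl_e$, Cauchy–Schwarz gives, for a vertex set $W$,
$$\sum_{e\text{ meets }W}l_e^*|F_i-F_j|\le C\,E_W(F)^{1/2}A(W)^{1/2}.\tag{4.2}$$
Here $E_W$ is the energy on the edges meeting $W$. Also $A_i\ge c\ell^2$, because the cell contains a cone of radius $c\ell$ and angle at least $\pi$.

Fix $\rho_0$ so small that the balls $B(x,C\rho_0)$ are convex discs carrying absolute curvature less than $\pi$. Alexandrov's isoperimetric inequality [BZ, §2] says that a disc with positive curvature $\omega^+$ satisfies $\mathrm{length}^2\ge2(2\pi-\omega^+)\,\mathrm{area}$. Filling holes, we conclude that a connected set $W\subset V\cap B(x,\rho_0)$ of perimeter $p$ satisfies
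$$A(W)\le p^2/2\pi,\qquad\operatorname{diam}_dW\le C(p+h).\tag{4.3}$$

*Step 2: potentials.* Let $v_i\in W\subset V\cap B(x,\rho)$, with $h\le\rho\le\rho_0$. Let $G$ vanish off $W$ and solve $LG=\delta_i$ on $W$. By the maximum principle, each set $\{G>t\}$, $t\ge0$, is connected. Let $a(t)$ and $p(t)$ be its area and perimeter.

The truncation $F=\min((G-t)_+,\sigma)$ has $E(F)\le\sum F\,LG\le\sigma$. By (4.2) and (4.3),
$$\sigma\sqrt{2\pi a(t+\sigma)}\le\int_t^{t+\sigma}p(s)\,ds=\sum_{e=jk}l_e^*|F_j-F_k|\le C\sqrt{\sigma a(t)}.$$
For a large constant $\sigma$, this gives $a(j\sigma)\le C4^{-j}\rho^2$.

Hence $\{G>j\sigma\}$ is empty once $j>C\log(1/\ell)$. The same inequality and (4.3) show that $\{G>(j+1)\sigma\}$ has diameter at most $C(2^{-j}\rho+h)$. For diffuse $\kappa\ge0$, we obtain
$$\sum G\kappa=\int_0^\infty\kappa(\{G>t\})\,dt\le C\big(\rho^2+h^2\log(1/\ell)\big).\tag{4.4}$$

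*Step 3: oscillation.* We may assume $r$ is small. Put $x=v_i$, $\rho=\sqrt r$ and $f_i-f_j=4\delta$. We may also assume that $\delta$ exceeds the bound (4.4) for $\kappa=|Lf|$.

Then the component $W$ of $\{f>f_i-\delta\}$ containing $v_i$ leaves $B(x,\rho)$. Otherwise the maximum principle on $W$ would give $\delta\le\sum G|Lf|$. Likewise, the component of $\{f<f_j+\delta\}$ containing $v_j$ leaves $B(x,\rho)$.

Take $t\in(f_j+\delta,f_i-\delta)$ and an annulus $s\le d(x,\cdot)\le2s$ with $Cr\le s\le\rho/2$. Every essential loop in the annulus meets both components, so it meets $\partial\{f>t\}$. By planar duality, $\partial\{f>t\}$ contains a path crossing the annulus. That path has length at least $cs$ in $P(u)$.

Integrate in $t$ and apply (4.1) and (4.2). The energy of $f$ near the annulus is at least $c\delta^2$. Summing over dyadic $s$ gives
$$\delta^2|\log r|\le CE(f)\le C\|f\|_\infty\sum|Lf|\le C.\qquad∎$$

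## 5. Compactness and consistency

**Lemma 5.1.** *If $u_n\in\mathcal U_M$ and $u_n\to\varphi$ with $\varphi$ continuous, then $d_{u_n}$ converges uniformly to the distance of $e^{2\varphi}g$.*

*Proof.* By Proposition 3.2(b), subsequences converge to length metrics $d_\infty$ that are bi-Lipschitz to $d$. By Proposition 3.2(c), $d_\infty(y,z)/d(y,z)\to e^{\varphi(x)}$ as $y,z\to x$. So $d_\infty$ and $e^{2\varphi}g$ give every curve the same length. ∎

We use two classical theorems.

* If polyhedral metrics on $S$ have uniformly bounded total absolute curvature and converge uniformly to a metric inducing the topology of $S$, then the limit has bounded integral curvature. The curvature and area measures converge weakly to those of the limit [AZ, Chs. VII–VIII].
* Away from cusps, such a limit is locally isometric to a metric $e^{2p}|dz|^2$, with curvature measure $-\Delta p$ and area measure $e^{2p}dx\,dy$ [Re, §7].

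**Theorem 5.2.** *Suppose $u_n\in\mathcal U_M$ and $K(u_n)$ is diffuse. Along a subsequence, $u_n\to\varphi$ for a continuous $\varphi$ with $\Delta\varphi\in L^\infty$, and*
$$K(u_n)\rightharpoonup(K_g-\Delta\varphi)\,dA,\qquad A(u_n)\rightharpoonup e^{2\varphi}dA.$$

*Proof.* Write $u=u_n$. Put $b=m+|K(0)|+|K(u)|$, which is positive and diffuse. The map $\Psi(v)=K(v)+bv$ has positive definite derivative, so it is injective on the convex set $\mathcal U_{M+2}$. Starting at $v_0=0$, solve
$$\Psi(v_s)=(1-s)\Psi(0)+s\Psi(u).$$
Then $|(L+b)\dot v_s|\le(M+1)b$, so the maximum principle gives $|\dot v_s|\le M+1$. Consequently $|L\dot v_s|+|K(v_s)|\le Cb$.

Proposition 4.1 applies to $\dot v_s$, uniformly in $s$. After integration, its conclusion holds for $v_s$. By $(*)$, $v_s$ therefore stays in a compact subset of $\mathcal U_{M+2}$. So the path reaches $s=1$, where $v_1=u$. The Arzelà–Ascoli argument now gives a continuous subsequential limit $\varphi$.

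By Lemma 5.1 and the first theorem above, the measures converge to the curvature and area of $e^{2\varphi}g$. The limiting curvature has bounded density, since $K(u_n)$ is diffuse.

In an isothermal chart $z$, the absence of curvature atoms gives $e^{2p}\in L^a_{\rm loc}$ for all finite $a$. Hence $\Delta p\in L^a_{\rm loc}$, and $p$ is continuous. The homeomorphism $z$ then has metric dilatation $1$ everywhere with respect to $g$, so it is conformal or anticonformal. Thus $e^{2p}|dz|^2=e^{2\varphi}g$, and the curvature measure is $(K_g-\Delta\varphi)\,dA$. ∎

Taking $u_n=0$ gives $K(0)\rightharpoonup K_g\,dA$ and $m\rightharpoonup dA$.

Fix a smooth $\varphi$ and $0<\delta\le1/40$. The cube $\mathcal B=\{\|u-\varphi\|_\infty\le\delta\}$ lies in some $\mathcal U_M$. Define
$$F(u)=K(u)-m(K_g-\Delta\varphi)+m(u-\varphi).$$

**Lemma 5.3.** *$F$ has degree $1$ on $\mathcal B$, and its zero $\varphi_n$ satisfies $\varphi_n\to\varphi$. In particular, $K(\varphi_n)/m\to K_g-\Delta\varphi$ uniformly.*

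*Proof.* For $0\le s\le1$, put
$$F_s(u)=K(u)-(1-s)K(0)-s\,m(K_g-\Delta\varphi)+m(u-s\varphi).$$
Any sequence of zeros with $\|u-s\varphi\|_\infty\le\delta$ has diffuse curvature. By Theorem 5.2, every limit $\psi$ of $u-s\varphi$ satisfies $-\Delta\psi+\psi=0$, so $\psi=0$.

The zero $u=0$ of $F_0$ can therefore be continued to $s=1$ without reaching the boundary of the moving cube. The derivative $L+m$ is positive definite, so the zero is unique and the degree is $1$. ∎

## 6. Proof of Theorem B

### Curved backgrounds

The following correspondence is as in [BPS, BL]. For $k=\pm1$, place each face in $\mathbb R^3$ or $\mathbb R^{2,1}$, respectively, so that the position vector has square $k(1-kq)$. Project it radially to the unit sphere or hyperboloid. The resulting triangles form $P^k$, whose metric is
$$\frac1{1-kq}\Big(g_P-\frac{k\,dq^2}{4(1-kq)}\Big)=(1+O(H^2))\,g_P.$$
The cosine, respectively hyperbolic cosine, of an edge length is
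$$\frac{1-k\langle X_i,X_j\rangle}{\sqrt{(1+kw_i)(1+kw_j)}}.$$
Substituting $\gamma_i=2e^{\hat u_i}/(1-k\varepsilon_ie^{2\hat u_i})$ gives the formulas of [Z, §3.2], with conformal factor $\hat u$ and the same coefficients $\varepsilon,\eta$.

Consider the angle at $v_i$ between $e=ij$ and the direction of $c_\tau$. Write $a=d_{ij}$, $p=p_{e,\tau}$ and $D=\big(1-k(a^2+p^2)/(1+kw_i)\big)^{1/2}$. This angle is $\arctan(p/a)$ in $P$ and $\arctan(p/(aD))$ in $P^k$. The difference is odd in $p$, with $p$-derivative
$$\frac{a}{a^2+p^2}\Big(\frac1D-1\Big)=\frac{ka}2\,(1+O(H^2)).$$
Integrate from $-p_{e,\tau'}$ to $p_{e,\tau}$ and sum over $e$. The angle defects of $P^k$ are
$$K_i^k=K_i-k(1+O(H^2))A_i.\tag{6.1}$$

### The degree argument

In each case below we define a continuous map $G$ on $\mathcal B$ and consider zeros of $sG+(1-s)F$. These zeros satisfy $|K|\le C(m+A)$. Their total absolute curvature is therefore bounded, and (4.1) shows that $K$ is diffuse. So Theorem 5.2 applies.

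It then suffices to show that every limit $\psi$ of $u-\varphi$ vanishes. Indeed, this excludes zeros on $\partial\mathcal B$ for large $n$. Hence $G$ has degree $1$, and its zeros converge to $\varphi$.

**Part 1, and part 2 for $k=0$.** Take $G=K-\kappa_n+m\sum_jm_j(u-\varphi)_j$. The limit equation is
$$-\Delta\psi+s\int\psi\,dA+(1-s)\psi=0.$$
Pairing it with $\psi$ gives $\psi=0$. At a zero of $G$, summing over the vertices and using Gauss–Bonnet shows that the last term of $G$ vanishes. So $K=\kappa_n$.

**The case $k=-1$.** Take $G=K^{k}$. The limit equation is
$$-\Delta\psi+se^{2\varphi}(e^{2\psi}-1)+(1-s)\psi=0,$$
and again $\psi=0$.

**The case $k=1$.** Let $x:(S,e^{2\varphi}g)\to\mathbb S^2\subset\mathbb R^3$ be an isometry. Put
$$m^*=e^{2\varphi}m,\qquad y=\sum_i m_i^*(u-\varphi)_i\,x_i,\qquad J=K^1+m^*(y\cdot x),\qquad G=J-2m^*\frac{\sum J_i}{\sum m_i^*}.$$
With respect to the round metric, the limit of $J$ has density
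$$N(\psi)=-\Delta\psi+1-e^{2\psi}+x\cdot\int\psi x.$$
The limit of $G$ is $N$ minus twice its mean. Its linearization has eigenvalue $2$ on constants, $4\pi/3$ on first spherical harmonics, and at least $4$ on higher harmonics. So its pairing with $\psi$ is at least $(2-C\delta)\|\psi\|_2^2$. For small $\delta$ this forces $\psi=0$.

We obtain $u_n\to\varphi$ with $G=0$, and hence $J=0$. That is,
$$K_i^1=-m_i^*(y\cdot x_i),\qquad y\to0.\tag{6.2}$$
It remains to show that $y=0$. Put $\epsilon=\sum|K_i^1|\le C|y|$. We claim that
$$\sum_iK_i^1x_i=o(\epsilon).\tag{6.3}$$
By (6.2), the left side is $-\frac{4\pi}3y+o(|y|)$. So the claim forces $y=0$ for large $n$.

To prove (6.3), fix a regular point $o$ of $P^1(u_n)$ and a tree of shortest paths from $o$ to the vertices. For each point $z$, choose a shortest path $\gamma_z$ from $o$ that follows the tree up to its last vertex. Let $\mathcal D(z)\in\mathbb S^2$ be the endpoint of its development, passing to the right of vertices.

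The holonomy of a simple loop is a product of rotations by the enclosed angle defects, so its angle is at most $\epsilon$. Likewise, changing sides at the vertices of a simple path changes its development by $O(\epsilon)$.

A shortest path from $z$ to $z'$ can be chosen to follow $\gamma_z$ until its last meeting with it, and to follow $\gamma_{z'}$ from its next meeting with that path. The three paths then form a simple loop with tails. Hence the distance from $\mathcal D(z)$ to $\mathcal D(z')$ is at most the distance from $z$ to $z'$ plus $C\epsilon$. Subsequential limits of $\mathcal D$ are therefore 1-Lipschitz maps between unit spheres.

The points $z$ for which $\gamma_z$ passes through a cone point have area $O(\epsilon)$. On the remaining points, $\mathcal D$ is injective and preserves area. So every limit is surjective, and a surjective 1-Lipschitz self-map of a compact metric space is an isometry.

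Finally, the loops that follow the tree and encircle single vertices have product $1$ in a suitable order. Their holonomies are rotations by $K_i^1$ about axes within $O(\epsilon)$ of $\mathcal D(v_i)$. Expanding the product gives $\sum K_i^1\mathcal D(v_i)=O(\epsilon^2)$. This proves (6.3). ∎

## 7. Proof of Theorem A

Write $R_i(u)=e^{-2u_i}K_i(u)/m_i$, and $R(\xi)=e^{-2\xi}(K_g-\Delta\xi)$ for smooth $\xi$. Lemma 5.3 provides $\xi_n\to\xi$ with $R(\xi_n)\to R(\xi)$ uniformly.

If $u,v\in\mathcal U_M$ and $u-v$ attains its maximum $a$ at $i$, then
$$R_i(u)\ge e^{-2a}R_i(v).\tag{7.1}$$
Indeed, $K_i(u)-K_i(v)$ is the integral of $(L(u-v))_i\ge0$ along the segment from $v$ to $u$.

Let $\Gamma=1+4\max_{S\times[0,T]}|R(\varphi)|$. Put $\vartheta(t)=\delta e^{\Gamma t}$, where $\delta>0$ is any number with $\vartheta(T)\le1/40$. We show that $|u_n-\varphi|<\vartheta$ on $[0,T]$ for large $n$. This also keeps $u_n$ in a compact subset of some $\mathcal U_M$, and so proves existence.

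Suppose that along a subsequence equality first occurs at $(x_n,t_n)\to(x_0,t_0)$. We treat the case $u_n=\varphi+\vartheta$; the other is symmetric. Put $\varphi^+=\varphi+\vartheta$. Choose $\eta>0$ and a smooth function $\zeta$ comparable to $d(x_0,\cdot)^2$. Set
$$\xi=\varphi^+(\cdot,t_0)+2\eta\zeta,\qquad\alpha(t)=\partial_t\varphi^+(x_0,t_0)(t-t_0)+C_\eta(t-t_0)^2.$$
For large $C_\eta$, Taylor's formula gives $\xi+\alpha\ge\varphi^++\eta\zeta+(t-t_0)^2$.

Let $(y_n,s_n)$ maximize $u_n-\xi_n-\alpha$ on $V_n\times[0,t_n]$. This function is $o(1)$ at $(x_n,t_n)$, and is at most $-\eta\zeta-(t-t_0)^2+o(1)$ everywhere. So the maximum tends to $0$, and $(y_n,s_n)\to(x_0,t_0)$. At $t=0$ the function is at most $-\delta+o(1)$, so $s_n>0$. By (7.1),
$$\alpha'(s_n)\le\dot u_n(y_n,s_n)\le\bar K-R(\xi)(x_0)+o(1).$$
Let $n\to\infty$ and then $\eta\to0$. Using the equation for $\varphi$, we get $\Gamma\vartheta\le(1-e^{-2\vartheta})R(\varphi)$ at $(x_0,t_0)$. This contradicts the choice of $\Gamma$.

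Now let $\chi(S)\le0$. By [Ha], $\varphi(t)$ converges to a smooth $\xi$ with $R(\xi)=\bar K$. Given a small $\delta$, choose $T$ such that $|\varphi(t)-\xi|<\delta/2$ for $t\ge T$. Then $|u_n(T)-\xi_n|<\delta$ for large $n$. This inequality persists for all later times:

* If $\chi<0$, then at a first upper contact (7.1) gives $\dot u_i\le\bar K(1-e^{-2\delta})+o(1)<0$. A lower contact is excluded in the same way.
* If $\chi=0$, choose $\xi_n$ exactly flat, by Theorem B. Then (7.1) shows that $\|u_n-\xi_n\|_\infty$ is nonincreasing.

This proves Theorem A. The convergence of distances in Theorems A and B follows from Lemma 5.1. ∎

## 8. Proof of Theorem C

In the upper half-space, each dome is the graph of $t=\sqrt q$. Here $q(z)$ is the supremum of $(R^2-|z-c|^2)_+$ over all empty discs, with center $c$ and radius $R$. These radii are at most $1$, so $0\le q\le1$ and $q$ is 2-Lipschitz. The isometry of the domes projects to a homeomorphism $F_n:\Omega\to\mathbb D$ extending $f_n$. Tildes will denote target objects.

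### Step 1: compactness

By [LW, Theorem 4.1], convex surfaces in the Poincaré ball have uniformly bounded Euclidean area. This bound is also used for compactness in [LL]. It implies that their area in a Euclidean ball of radius $s$ is at most $Cs^2$. For balls near the ideal sphere, rescale by a Möbius map. For the others, compare with the area of the bounding hyperbolic sphere.

For $z\in\hat{\mathbb C}$, let $\hat z$ be the point $(z,t(z))$, viewed in the closed ball. The maps $z\mapsto\hat z$ and their inverses are uniformly equicontinuous for the spherical metric. The isometry of the domes is conformal for the Euclidean metric of the ball.

Fix $x\in\hat{\mathbb C}$. Let $\lambda(s)$ be the Euclidean length of the image of the part of the dome at distance $s$ from $\hat x$. The coarea inequality, Cauchy–Schwarz and the area bounds give
$$\int_a^b\lambda(s)\,\frac{ds}s\le C\sqrt{\log(b/a)}\qquad(b\ge2a).$$
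Choose a level with small $\lambda(s)$ and take a separating component of it. We find that for every $\epsilon>0$ there is a $\delta>0$, independent of $n$ and $x$, with the following property.

> Some continuum $\Gamma$ in the $\epsilon$-disc about $x$ separates the $\delta$-disc from the exterior of the $\epsilon$-disc, and each component of $F_n(\Gamma\cap\Omega)$ has diameter less than $\epsilon$.

The same holds for $F_n^{-1}$.

If the closed $\epsilon$-disc lies in $\Omega$, then the small continuum $F_n(\Gamma)$ separates the image of the $\delta$-disc from $\hat{\mathbb C}\setminus\mathbb D$. So the maps $F_n$ are locally equicontinuous. So are their inverses, because $\hat{\mathbb C}\setminus\Omega$ is a nondegenerate continuum. Pass to limits $F$ and $G$ of $F_n$ and $F_n^{-1}$.

Suppose $F(z)\in\partial\mathbb D$. Apply the property to $F_n^{-1}$ at $F(z)$. The continuum $\Gamma$ separates $F_n(z)$ from $0$ and meets $\hat{\mathbb C}\setminus\mathbb D$. Each component of $\Gamma\cap\mathbb D$ accumulates on $\partial\mathbb D$, so its preimage lies within $\epsilon$ of $\partial\Omega$. For small $\epsilon$, these preimages miss a fixed path from $z_0$ to $z$. This is a contradiction.

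Thus $F(\Omega)\subset\mathbb D$, and symmetrically $G(\mathbb D)\subset\Omega$. Hence $F$ is a homeomorphism with inverse $G$.

In particular, $W_n$ becomes dense in $\mathbb D$. So over compact sets both domes are polyhedral for large $n$, and they project to planar Delaunay decompositions with circumradii tending to zero.

### Step 2: the function $U_n=\log(\tilde t\circ F_n/t)$ is locally bounded

We need a planar fact.

*Let $\gamma,\tilde\gamma$ be closed convex polygons of equal length, parametrized by arclength, with $0$ inside $\tilde\gamma$. Then $|\gamma|<|\tilde\gamma|$ cannot hold everywhere.*

Suppose it does. Translate $\gamma$ so that the point of its convex hull nearest to $0$ moves to $0$. This does not increase $|\gamma|$. After a further small translation, $0$ is inside $\gamma$.

For either polygon, half the squared norm is a function $a$ satisfying $a''\le1$ and $2a-a'^2\ge c>0$. The total angle about $0$ is
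$$\Theta(a)=\oint\frac{\sqrt{2a-a'^2}}{2a}=2\pi.$$
Both inequalities survive mollification and linear interpolation. Along the interpolation from $a$ to $\tilde a$, the first variation is
$$\frac{d}{ds}\Theta(a_s)=-\oint\frac{1-a_s''}{(2a_s-a_s'^2)^{3/2}}\,(\tilde a-a)\le-c'<0,$$
uniformly in the mollification. This contradiction proves the fact.

Take a closed disc $B\subset\Omega$ with center $x$ and radius $r$, and a disc $\tilde B$ containing $F(B)$ in its interior. On the source dome put
$$\Lambda=\frac{r^2-|z-x|^2-t^2}{2rt}.$$
This is the hyperbolic sine of the signed distance to the hemisphere over $B$. Define $\tilde\Lambda$ from $\tilde B$ in the same way, and pull it back by the isometry.

In the hyperboloid model, $\Lambda$ is linear on the cone over each source face. On the cones over source faces meeting $B$, the function $\tilde\Lambda$ is positive and concave. Indeed, the supporting hemispheres of the target are small and lie under the hemisphere over $\tilde B$, so the target bends towards that hemisphere at every edge. The maximum $\beta$ of $\Lambda/\tilde\Lambda$ is therefore attained at a vertex $v$ inside $B$.

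Send $v$ and $f_n(v)$ to infinity by Möbius maps. The two cusps become vertical prisms over convex polygons $\gamma,\tilde\gamma$. Normalize so that the isometry preserves height $y$ and arclength, and so that $\partial B,\partial\tilde B$ become circles about $0$ of radii $\rho,\tilde\rho$. The point $0$ is inside $\tilde\gamma$, because all closed empty discs through $f_n(v)$ lie inside $\tilde B$. On the prism,
$$\Lambda=\frac{|\gamma|^2+y^2-\rho^2}{2\rho y},$$
and similarly for $\tilde\Lambda$.

Letting $y\to\infty$ gives $\beta=\tilde\rho/\rho$. The inequality $\Lambda\le\beta\tilde\Lambda$ now reads $|\gamma|^2-\rho^2\le|\tilde\gamma|^2-\tilde\rho^2$. By the planar fact, $\beta\le1$.

So $\Lambda\le\tilde\Lambda$, which bounds $U_n$ from above near $x$. Exchanging source and target bounds it from below.

### Step 3: conformality

Fix $x\in\Omega$ and a closed square $Q\subset\Omega$ centered at $x$. Glue $Q$ into a flat torus with vertex set $V_n\cap\operatorname{int}Q$ and zero weights. Its Delaunay triangulation has size $O(1/n)$, so Proposition 3.2 applies with $h=C/n$.

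For zero weights, the section $\langle X,X\rangle=1$ of $\mathcal C$ has metric $(g_P+dt^2)/t^2$, where $t=\sqrt q$, and $\Phi=1/t$ on it. Away from $\partial Q$, this section is the source dome.

Let $u_n$ be the vertex values of $U_n$. They are bounded, by Step 2. Over $\frac9{10}Q$, the function $\Phi$ of $P(u_n)$ and the homogeneous extension of $1/\tilde t$ are both concave and have the same vertex values. The faces of both have diameters tending to zero, by Proposition 3.2 and Step 1. The uniqueness argument of §3 therefore shows that they agree over $\frac23Q$. On that square, $F_n$ is a local isometry from $P(u_n)$ to the plane.

Join $0$ to $u_n$ by the path $v_s$ defined by
$$K(v_s)=0\ \text{ on }V_n\cap\tfrac12Q,\qquad v_s=su_n\ \text{ elsewhere}.$$
The Dirichlet restriction of $L$ is positive definite. The derivative $\dot v_s$ is discrete harmonic in $\frac12Q$, so it is bounded by $\|u_n\|_\infty$. Thus the path exists up to $s=1$, and $v_1=u_n$ by strict monotonicity.

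Take a Lipschitz cutoff $\eta$ that is a function of $d_{v_s}(x,\cdot)$, equals $1$ near $x$, and is supported in $\frac12Q$. Testing the harmonic equation against $\eta^2\dot v_s$ bounds the energy of $\dot v_s$ near $x$ by
$$CE(\eta)\le C\sum l_el_e^*\le C.$$
There are no cone points near $x$, so (4.1) holds there. Step 3 of Proposition 4.1 now applies, with the exact maximum principle in place of (4.4). After integration in $s$, it gives
$$\operatorname{osc}_{B(x,\rho)}u_n\le C|\log\rho|^{-1/2}\qquad\text{for small }\rho\ge h.$$

By Proposition 3.2(c), $|F(y)-F(z)|/|y-z|$ tends to a positive limit as $y,z\to x$. So the orientation-preserving homeomorphism $F$ has metric dilatation $1$ everywhere, and is conformal.

Every subsequential limit is therefore a conformal bijection $\Omega\to\mathbb D$ sending $z_0$ to $0$. Such maps differ only by rotations. ∎

## 9. Sharpness of $(*)$

**Proposition 9.1.** *For every $a>0$ there are geodesic triangulations of a smooth torus, with $h\to0$ and $\limsup h^2\log(1/\ell)\le a$, for which no choice of flat Yamabe factors $u_n$ converges uniformly to a continuous function.*

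*Proof.* Let $\Lambda$ be the hexagonal lattice. Take a conformal metric $g$ on $\mathbb C/\Lambda$ with $K_g(0)>0$. Start from the lattice triangulation with vertices $\Lambda/n$.

In five of the six triangles at $0$, choose a point $z_j/n$ near the centroid, with the $z_j$ generic and fixed. Insert the points $2^{-k}z_j/n$ for $0\le k\le N=\lceil a'n^2\rceil$. Join consecutive points on each ray, join the innermost to $0$, and join each point to the two outer corners of its triangle. Then $\limsup h^2\log(1/\ell)\le a$ if $a'$ is small.

Angle comparison gives $K_i(0)\ge0$ near the origin. The untouched sixth triangle gives an angle defect of at least $ch^2$ at the origin.

All angles are bounded away from $\pi$. So the initial polyhedral surface is locally $(1+o(1))$-bi-Lipschitz to a multiple of the planar metric. The rays leave no gap as large as $\pi$, and the point set is self-similar and generic. Its planar Delaunay triangulation therefore has finitely many local shapes, all strictly Delaunay. Straightening its edges gives a Delaunay triangulation of $P(0)$ that is uniformly nondegenerate and uniformly strict.

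Suppose flat factors $u_n$ converge uniformly. Then no flips occur along $su_n$, and the conductances $l_e^*/l_e$ stay bounded. The averaged operator $\bar L=\int_0^1L_{su_n}ds$ satisfies $\bar L(-u_n)=K(0)$.

The origin is separated from the other lattice points by at least $cN$ disjoint edge cuts of bounded conductance. So the Green function of the cluster, consisting of the origin and the inserted points, is at least $cN$ at the origin. Since $K(0)\ge0$ on the cluster, the oscillation of $u_n$ on $B(0,Ch)$ is at least $cNh^2\ge c'a'$. This contradicts uniform convergence. ∎
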